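# The dimension-dependent complexity of Goldstein stationarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang, Lin, Jegelka, Sra and Jadbabaie showed that a $(\delta,\epsilon)$-stationary point of a Lipschitz function on $\mathbb R^d$ can be found with $\tilde O(\delta^{-1}\epsilon^{-3})$ exact first-order queries. The best known dimension-dependent bound is $\tilde O(d\,\delta^{-1}\epsilon^{-2})$. We prove that $\tilde O(\sqrt d\,\delta^{-1}\epsilon^{-2})$ gradients suffice, and that $\tilde O(d^3\delta^{-1}\epsilon^{-1})$ function values suffice. We also prove lower bounds against arbitrary randomized algorithms. Up to logarithmic factors, these determine the gradient complexity in every dimension above a polylogarithmic threshold. They also show that the rate $\delta^{-1}\epsilon^{-3}$ is optimal for first-order methods exactly when $d\gtrsim\epsilon^{-2}$.

## 1. Introduction

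Let $f:\mathbb R^d\to\mathbb R$ be $L$-Lipschitz with $f(x_0)-\inf f\le\Delta$, and let $\partial f$ be its Clarke subdifferential. A point $x$ is *$(\delta,\epsilon)$-stationary* if
$$\operatorname{dist}\Big(0,\ \operatorname{conv}\bigcup_{|y-x|\le\delta}\partial f(y)\Big)\le\epsilon .$$
Besides $d$, the problem has two scale-free parameters,
$$N=\frac{\Delta}{\delta\epsilon},\qquad \kappa=\frac L\epsilon .$$
We assume $N\ge1$ and $\kappa\ge2$.

A *value oracle* returns $f(y)$. A *gradient oracle* returns $\nabla f(y)$, and need only do so for almost every $y$. A *first-order oracle* returns both. All oracles are exact, and we count only oracle calls. The notation $\tilde O$ hides powers of $\log(dN\kappa)$.

### Previous results

**Upper bounds.** The main exact-oracle theorem of Zhang et al. [1] gives $\tilde O(N\kappa^2)$ queries, for directionally differentiable $f$ and a directional subgradient oracle. Davis et al. [2] and Tian, Zhou and So [3] removed these two assumptions. Cutkosky, Mehta and Orabona [4] obtained $O(N\kappa^2)$ even with stochastic gradients.

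Using cutting planes, Davis et al. [2] obtained $\tilde O(Nd\kappa)$ first-order queries, and $\tilde O(Nd)$ if $f$ is also weakly convex. With values alone, the best known bound is $O(Nd\kappa^2)$, due to Kornowski and Shamir [5].

**Lower bounds.** Kornowski [6] recently proved $\Omega(N\kappa^2)$ for zero-respecting algorithms, in dimension $\Theta(N\kappa^2)$ and in the range $N\lesssim\kappa^2$. For arbitrary randomized first-order algorithms, $\Omega(\kappa^2)$ is known in high dimension [7]. Xia and Yuan [8] proved $\Omega(d\min\{N,\kappa^2\})$ for exact values in high dimension. Deterministic algorithms need exponentially many queries [9, 10].

### New results

**Theorem 1.** There is a randomized algorithm, using only the gradient oracle, that almost surely stops and returns a $(\delta,\epsilon)$-stationary point. Its expected number of queries is at most
$$(8N+17)\Big\lceil\min\big\{32\kappa^2,\ 12\kappa\sqrt{d\log 4\kappa}\big\}\Big\rceil .$$

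The algorithm also works with the oracle of [1], and it certifies its output. Restarting therefore gives failure probability $\gamma$ at the cost of a factor $O(\log(1/\gamma))$.

**Theorem 2.** For $\gamma\in(0,1)$, there is a randomized algorithm, using only the value oracle, that returns a $(\delta,\epsilon)$-stationary point with probability at least $1-\gamma$ after
$$O\big(Nd^3\log^5(dN\kappa/\gamma)\big)$$
queries.

Thus the dependence on the Lipschitz constant can be made polylogarithmic, with no regularity assumption on $f$.

**Theorem 3.** There are absolute constants $c,C>0$ with the following property. Let $N\ge C$, $d\ge C\log^2N$ and $\kappa\ge C\log^3N$. Suppose a randomized algorithm makes at most $Q$ queries and returns a $(\delta,\epsilon)$-stationary point with probability at least $1/2$ on every $C^\infty$ instance. Then:

(a) with the first-order oracle, $\displaystyle Q\ge \frac{cN\min\{\kappa^2,\ d\}}{\log^5N\,\log\kappa}$;

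(b) with the gradient oracle, $\displaystyle Q\ge \frac{cN\min\{\kappa^2,\ \sqrt d\,\kappa\}}{\log^5N\,\log\kappa}$.

The table omits logarithmic factors.

| Oracle | Previous upper bound | Upper bound now | New lower bound |
|---|---|---|---|
| gradient | $N\kappa^2$ | $N\min\{\kappa^2,\sqrt d\,\kappa\}$ | $N\min\{\kappa^2,\sqrt d\,\kappa\}$ |
| first-order | $N\min\{\kappa^2,d\kappa\}$ | $N\min\{\kappa^2,\sqrt d\,\kappa,d^3\}$ | $N\min\{\kappa^2,d\}$ |
| value | $Nd\kappa^2$ | $N\min\{d\kappa^2,d^3\}$ | $N\min\{\kappa^2,d\}$ |

In the range of Theorem 3, and up to logarithmic factors, this has three consequences.

* The gradient complexity is determined.
* The rate of [1] is optimal for first-order methods if and only if $d\gtrsim\kappa^2$.
* In polylogarithmic dimension, the complexity is $N$ with function values and $N\kappa$ without them.

The first-order complexity for $d\ll\kappa^2$ is not fully determined: a factor of at most $\min\{\kappa/\sqrt d,\,d^2\}$ separates our bounds. The value complexity also remains open.

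## 2. Preliminaries

Replacing $f(x)$ by $f(x_0+\delta x)/(\delta\epsilon)$, we assume from now on that
$$x_0=0,\qquad \delta=\epsilon=1,\qquad L=\kappa,\qquad \Delta=N .$$
"Stationary" means $(1,1)$-stationary, and $B$ is the closed unit ball. We use four standard facts.

* **(F1)** Under a log-concave probability density, every halfspace containing the mean has mass at least $1/e$ [11].
* **(F2)** If $V$ has density proportional to $e^{-\lambda|v|^2/2}$ on a convex body, then $\Pr[\langle g,V-\mathbb EV\rangle\ge a]\le e^{-\lambda a^2/(2|g|^2)}$ for $a>0$. This follows from the Brascamp–Lieb variance inequality [12] applied to exponential tilts.
* **(F3)** If the uniform law on a convex body $K\subset\mathbb R^d$ has mean $w$ and covariance $\Sigma$, then $|\Sigma^{-1/2}(v-w)|\le d+1$ for all $v\in K$ [13].
* **(F4)** There is an absolute constant $c_0\in(0,1]$ such that $\mathbb E|X|\ge c_0(\mathbb EX^2)^{1/2}$ for every real log-concave $X$ [11].

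## 3. Proof of Theorem 1

We apply cutting planes to the set of candidate directions, as in [2], and take a short step after every query, as in [4]. The gain comes from the depth of the cuts. If cuts are rare and the function still fails to decrease, then the cuts must be deep. A Gaussian weight bounds their total depth. Related $\sqrt d$ regret bounds were recently obtained in online inverse optimization [14, 15]; we do not use them.

Set
$$\lambda=2d\log4\kappa,\qquad T=\Big\lceil\min\{32\kappa^2,\,12\kappa\sqrt{d\log4\kappa}\}\Big\rceil,\qquad \eta=\frac1{2T}.$$
Let $\mu$ be the probability measure on $B$ with density proportional to $e^{-\lambda|v|^2/2}$.

**Algorithm.** An epoch starts at a point $z$, initially $0$, with $x_1=z$ and $K_1=B$. For $t=1,\dots,T$:

1. Let $w_t$ be the mean of $\mu$ conditioned on $K_t$. Put $x_{t+1}=x_t-\eta w_t$.
2. Draw $y_t$ uniformly from $[x_t,x_{t+1}]$ and, independently, $\zeta_t$ uniformly from $\kappa^{-1}B$. Query $g_t=\nabla f(y_t+\zeta_t)$.
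3. If $\operatorname{conv}\{g_1,\dots,g_t\}$ meets $B$, stop and return $z$.
4. Otherwise put $K_{t+1}=K_t\cap\{v:\langle g_t,v\rangle\ge1/2\}$.

The next epoch starts at $x_{T+1}$. Every query of an epoch lies within $\eta T+1/\kappa\le1$ of $z$, so a returned point is stationary.

**Lemma 4.** Suppose an epoch has not stopped in its first $s\le T$ steps. Then $K_{s+1}$ is a convex body, and the numbers $a_t=(1/2-\langle g_t,w_t\rangle)_+$ satisfy $\sum_{t\le s}a_t\le T/4$.

*Proof.* By separation, some unit vector $u$ has $\langle g_t,u\rangle\ge1$ for all $t\le s$. Since $|g_t|\le\kappa$, the set $K_{s+1}$ contains the ball of radius $1/(4\kappa)$ about $3u/4$. Hence
$$\mu(K_{s+1})\ge e^{-\lambda/2}(4\kappa)^{-d}=e^{-\lambda}.$$

If $a_t>0$, every $v\in K_{t+1}$ satisfies $\langle g_t,v-w_t\rangle\ge a_t$. By (F1) and (F2),
$$\frac{\mu(K_{t+1})}{\mu(K_t)}\le\min\Big\{1-\frac1e,\ \exp\Big(-\frac{\lambda a_t^2}{2\kappa^2}\Big)\Big\}.$$
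So at most $2.2\lambda$ of the $a_t$ are nonzero, and $\sum a_t^2\le2\kappa^2$. By Cauchy–Schwarz,
$$\sum_{t\le s}a_t\le\min\big\{\kappa\sqrt{2T},\ 3\kappa\sqrt{d\log4\kappa}\big\}\le T/4.\qquad\square$$

Call $\eta\langle g_t,w_t\rangle$ the *gain* of a step. By Lemma 4, an epoch completed without stopping has total gain at least $\eta(T/2-T/4)=1/8$. Any initial part of an epoch, including a possible stopping step, has gain at least $-\eta(T/4+\kappa)\ge-1$.

Let $F(x)=\mathbb Ef(x+\zeta)$ with $\zeta$ uniform on $\kappa^{-1}B$. Then $F$ is $C^1$, $\nabla F(x)=\mathbb E\nabla f(x+\zeta)$, and $F(0)-\inf F\le N+1$. Integrating along $[x_t,x_{t+1}]$ shows that the expected gain of a step, given the past, is $F(x_t)-F(x_{t+1})$.

Truncate the run after $n$ queries, and let $C_n$ count the epochs completed without stopping. Telescoping gives
$$\mathbb EC_n/8-1\le N+1 .$$
Letting $n\to\infty$, the expected number of epochs, including the last, is at most $8N+17$. This proves Theorem 1. $\square$

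The oracle of [1], called with direction $w_t$, returns a Clarke subgradient whose inner product with $w_t$ is the directional derivative. The proof uses nothing more.

## 4. Proof of Theorem 2

Let $\Lambda=\log(C_0dN\kappa/\gamma)$, where $C_0$ is a sufficiently large absolute constant. No other constant in this section depends on $C_0$.

**Proposition 5.** There is a procedure that, given $z$, makes $O(d^3\Lambda^5)$ value queries and either returns $z'$ with $f(z')\le f(z)-1/16$ or gives up. If $z$ is not stationary, it gives up with probability at most $2e^{-\Lambda}$.

To deduce Theorem 2, iterate the procedure from $0$ and output the point at which it gives up. There are at most $16N+1$ calls, so the error probability is at most $34Ne^{-\Lambda}\le\gamma$.

To prove the proposition, we threshold $f$, which removes its scale. We then show that a Gaussian smoothing of the thresholded function, at a random scale, has a gradient that gives a useful cut. Cuts from smoothed transforms of an objective were used for star-convex optimization by Lee and Valiant [16].

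### 4.1 The procedure

Translate so that $z=0$ and $f(0)=0$. Put $h(y)=f(y)+|y|/4$, which is $2\kappa$-Lipschitz. Set
$$\sigma_1=e^{-2\Lambda},\qquad\sigma_0=e^{-6\Lambda},\qquad r=\frac1{4\kappa\sqrt d},\qquad\alpha=\frac{c_0}{10^4\Lambda}.$$
Below, $\xi,\xi',\xi_i$ are independent standard Gaussian vectors.

We maintain a convex set $K$, initially $B$, for at most $R=O(d\Lambda^2)$ rounds. We give up if the rounds run out, or as soon as $K$ contains no ball of radius $r$.

At the start of a round, let $V$ be uniform on $K$ and write
$$w=\mathbb EV,\qquad M=(\mathbb EVV^{\top})^{1/2},\qquad \bar v=M^{-1}v .$$
We have $M^2=\Sigma+ww^\top$. Using (F3), the inclusion $K\subset B$, and the ball of radius $r$ inside $K$, we get
$$|\bar w|\le1,\qquad |\bar v|\le d+2\ \ (v\in K),\qquad \mathbb E|M\xi|^2\le1,\qquad \|M^{-1}\|\le\frac{d+2}r. \tag{1}$$

A round has four steps.

**Step 1.** Let $b=w/|w|$, or any unit vector if $w=0$. If $f(b/2)\le-1/16$, return $b/2$. Otherwise $h(b/2)>1/16$, while $h(0)=0$.

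**Step 2.** Draw $\theta$ uniformly from $[1/48,\,2/48]$, and define
$$H(y)=\mathbf 1[h(y)\ge\theta],\qquad F_\sigma(y)=\mathbb EH(y+\sigma M\xi),$$
$$g_\sigma(y)=\mathbb E[H(y+\sigma M\xi)\,\xi]=\sigma M\nabla F_\sigma(y).$$
Note that $|g_\sigma|\le1$. By Markov's inequality, both $F_{\sigma_1}(0)$ and $1-F_{\sigma_1}(b/2)$ are at most $96\kappa\sigma_1\le1/2$.

Put $J=\lceil4|\bar b|/\sigma_1\rceil$ and $a=b/(2J)$. Since $|\bar b|\ge1$,
$$\sigma_1/16\le|\bar a|\le\sigma_1/8,\qquad J\le5(d+2)/(r\sigma_1). \tag{2}$$

Run bisection on the points $0,a,\dots,Ja$. At each midpoint, estimate $F_{\sigma_1}$ from $O(\Lambda^3)$ samples. The midpoint becomes the left endpoint if the estimate is at most $1/2$, and the right endpoint otherwise.

There are $O(\Lambda)$ estimates. By Hoeffding's inequality, all are accurate to within $\alpha$ with probability at least $3/4$. In that case the final interval $[ja,(j+1)a]$ satisfies
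$$F_{\sigma_1}(ja)\le\tfrac12+\alpha,\qquad F_{\sigma_1}((j+1)a)\ge\tfrac12-\alpha. \tag{3}$$

**Step 3.** Independently draw $Y$ uniformly from $[ja,(j+1)a]$ and $\log\sigma$ uniformly from $[\log\sigma_0,\log\sigma_1]$. Put
$$Z=Y+\sqrt{\sigma_1^2-\sigma^2}\,M\xi',\qquad g=g_\sigma(Z).$$

**Step 4.** Compute $\hat g=\frac1n\sum_{i\le n}H(Z+\sigma M\xi_i)\xi_i$. Replace $K$ by
$$K'=\{v\in K:\langle\hat g,\bar v\rangle\le2\alpha\}.$$

For fixed $v\in K$, the variable $H(Z+\sigma M\xi_i)\langle\xi_i,\bar v\rangle$ is bounded in absolute value by $|\langle\xi_i,\bar v\rangle|$. By (1), it is sub-Gaussian with parameter $O(d)$. We can therefore choose $n=O(d^2\Lambda^3)$ so that, conditionally on Steps 1–3,
$$\Pr\big[|\langle\hat g-g,\bar v\rangle|>\alpha\big]\le e^{-4\Lambda}\qquad\text{for each fixed }v\in K. \tag{4}$$

The total number of queries is $O(R(n+\Lambda^4))=O(d^3\Lambda^5)$.

### 4.2 The volume decreases

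**Lemma 6.** In a round that does not return at Step 1, $\mathbb E\operatorname{vol}K'\le(1-c_1/\Lambda)\operatorname{vol}K$, where $c_1=c_0^2/4096$.

*Proof.* For fixed $\theta$, $j$ and $\sigma$, define
$$W_j(\sigma)=\mathbb E\big[F_\sigma(Z)(1-F_\sigma(Z))\big],$$
with $Y$ and $Z$ as in Step 3. This is half the probability that $H(Z+\sigma M\xi_1)\ne H(Z+\sigma M\xi_2)$.

For fixed $j$, the law of these two points does not depend on $\theta$. The threshold separates two given values of $h$ with probability at most 48 times their difference. Hence
$$\mathbb E_\theta W_j(\sigma_0)\le\tfrac12\cdot48\cdot2\kappa\sigma_0\sqrt2\le68\kappa\sigma_0 .$$
By Markov's inequality and (2), the probability that $W_j(\sigma_0)>1/16$ for some $0\le j<J$ is at most $1088\kappa J\sigma_0\le1/4$.

So with probability at least $1/2$, Step 2 produces $\theta$ and $j$ satisfying both (3) and $W_j(\sigma_0)\le1/16$. Condition on such an outcome.

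*The size of $g$.* By (2), $|\langle\nabla F_{\sigma_1},a\rangle|\le|\bar a|/\sigma_1\le1/8$. With (3), this gives $F_{\sigma_1}\in[1/4,3/4]$ on the whole interval. Thus $W_j(\sigma_1)\ge3/16$.

The heat semigroup $\mathcal P_s\varphi(y)=\mathbb E\varphi(y+\sqrt sM\xi)$ satisfies
$$\frac{d}{ds}\,\mathcal P_{\sigma_1^2-s}\big[(\mathcal P_sH)^2\big]=-\mathcal P_{\sigma_1^2-s}\big[|M\nabla \mathcal P_sH|^2\big].$$
Also, $\mathbb E[F_\sigma(Z)\mid\sigma]$ does not depend on $\sigma$. It follows that $W_j'(\sigma)=\frac2\sigma\,\mathbb E[|g|^2\mid\sigma]$. Since $\sigma$ has density $1/(4\Lambda\sigma)$ and $|g|\le1$,
$$m:=\mathbb E|g|\ \ge\ \mathbb E|g|^2=\frac{W_j(\sigma_1)-W_j(\sigma_0)}{8\Lambda}\ \ge\ \frac1{64\Lambda}. \tag{5}$$

*The position of the cut.* The vector $w$ is a nonnegative multiple of $a$. By the semigroup property and (1)–(3),
$$\mathbb E[\langle g,\bar w\rangle\mid\sigma]=\sigma\,\mathbb E\langle\nabla F_{\sigma_1}(Y),w\rangle=\sigma\frac{|\bar w|}{|\bar a|}\big(F_{\sigma_1}((j+1)a)-F_{\sigma_1}(ja)\big)\ge-32\alpha. \tag{6}$$

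*The volume removed.* Let $X=\langle g,\bar V\rangle$, with $V$ uniform on $K$ and independent of $g$. Given $g$, the variable $X$ is log-concave with second moment $|g|^2$. Hence $\mathbb E|X|\ge c_0m$ by (F4), and $\mathbb EX^2\le m$. By (5) and (6),
$$\mathbb E(X-3\alpha)_+\ge\tfrac12(\mathbb E|X|+\mathbb EX)-3\alpha\ge\tfrac12c_0m-19\alpha\ge\tfrac14c_0m .$$
Cauchy–Schwarz now gives
$$\Pr[X>3\alpha]\ge \frac{c_0^2m}{16}\ge \frac{c_0^2}{1024\Lambda}.$$
By (4), each $v\in K$ with $\langle g,\bar v\rangle>3\alpha$ is removed with probability at least $1/2$. The conditioning costs another factor $1/2$. $\square$

### 4.3 Descent directions survive

Suppose $0$ is not stationary. By separation, some unit vector $u$ has $\langle p,u\rangle\le-1$ for all $p\in\partial f(y)$ and $y\in B$. Consider the $2d$ points
$$v=\tfrac34u\pm\tfrac1{4\kappa}e_i,\qquad i=1,\dots,d .$$
They lie in $B$, and their convex hull contains a ball of radius $r$. Each satisfies $\langle p,v\rangle\le-1/2$ for all $p$ as above. By the mean value theorem for Clarke subgradients, $h$ is nonincreasing in direction $v$ inside $B$. The same is therefore true of $H$.

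Fix one such $v$ that is still in $K$. Except with probability $16\sigma_1^2$, we have $|Z|\le3/4$. Assume this, and let $\xi^*$ be the reflection of $\xi$ in $\bar v^\perp$. Then
$$\langle g,\bar v\rangle=\tfrac12\,\mathbb E_\xi\Big[\big(H(Z+\sigma M\xi)-H(Z+\sigma M\xi^*)\big)\langle\xi,\bar v\rangle\Big].$$
The two arguments of $H$ differ by $2\sigma\langle\xi,\bar v\rangle v/|\bar v|^2$. So the integrand is nonpositive when both lie in $B$, which fails with probability at most $32\sigma_1^2$. By Cauchy–Schwarz and (1),
$$\langle g,\bar v\rangle\le3(d+2)\sigma_1\le\alpha .$$
By (4) and a union bound, all $2d$ points survive every round, except with probability
$$R(16+2d)e^{-4\Lambda}\le e^{-\Lambda}.$$

If they survive, the procedure can give up only by completing $R$ rounds with $\operatorname{vol}K\ge r^d\operatorname{vol}B$. By Lemma 6 and Markov's inequality, this has probability at most $r^{-d}(1-c_1/\Lambda)^R$. For $R=\lceil2d\Lambda^2/c_1\rceil$, that is at most $e^{-\Lambda}$. This proves Proposition 5 and Theorem 2. $\square$

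## 5. Proof of Theorem 3

We hide a long sequence of random sign vectors, called keys. A query reveals only $O(\log k)$ bits about a key of length $k$, because it sees the key through a single order statistic. Kornowski's construction [6] also uses an order statistic, the median, in each of its blocks.

To keep the dimension small, we place the keys on a binary tree and reuse coordinates, in the spirit of Bennett's checkpointing [17]. Xia and Yuan [8] also use recursive constructions to enlarge the range of $\Delta$.

### 5.1 The construction

Fix an integer $h\ge1$ and a multiple $k$ of 10 with $k\ge1000h$. Work in $\mathbb R^n$, where $n=d-1\ge2(h+1)k$. For each height $\ell\in\{0,\dots,h\}$, reserve two blocks of $k$ coordinates, a left and a right *register*. All registers are disjoint.

Take a complete binary tree of height $h$, with leaves at height 0. A node uses the left or right register of its height, according as it is a left or right child. The root uses the left one.

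Each node $v$ has an independent uniform key $s^v\in\{\pm1\}^k$. If $v$ has height $\ell$ and its register holds $x_1,\dots,x_k$, put
$$z^v(x)=2^{-\ell}(s^v_1x_1,\dots,s^v_kx_k).$$
Let $q_j(z)$ be the $(jk/10)$-th smallest entry of $z$, and write $[t]=\min\{1,\max\{0,t\}\}$. Define
$$S_v=[q_3(z^v)-1],\qquad T_v=[q_2(z^v)-3],\qquad G_v=\Big[\frac{q_1(z^v)+5}{10}\Big].$$

Let $D_\ell=\ell2^\ell$. For a leaf, set $\Gamma_v=G_v$ and $P_v=0$. For a node $v$ of height $\ell\ge1$, with left child $a$ and right child $b$, set
$$\Gamma_v=2^\ell\max\{S_v,T_b\}\,G_v,$$
$$P_v=\Gamma_a+(1-T_a)P_a+T_a(D_{\ell-1}+\Gamma_b+P_b).$$
By induction, $0\le\Gamma_v\le2^\ell$ and $0\le P_v\le D_\ell$. Write $E_v=\Gamma_v+P_v$, and define
$$\Pi(x)=\frac1{25k}\sum_i\big(|x_i|-2^{\ell(i)}\big)_+,\qquad \phi=\Pi-E_{\rm root},\qquad f(x)=10^5\,\phi\Big(\frac{\sqrt k}{40}x\Big).$$
The sum runs over all register coordinates, and $\ell(i)$ is the height of the register containing $i$.

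Order statistics are 1-Lipschitz, so each $\Gamma_v$ is 3-Lipschitz. In passing from height $\ell-1$ to height $\ell$, the Lipschitz constant of $P_v$ increases by at most
$$6+2^{1-\ell}(2D_{\ell-1}+2^{\ell-1})=2\ell+5 .$$
The function $\Pi$ is $h$-Lipschitz. So $\phi$ is $11h^2$-Lipschitz, and
$$\operatorname{Lip}f\le L_0:=10^5h^2\sqrt k,\qquad f(0)-\inf f\le10^5(h+1)2^h. \tag{7}$$

Say that $x$ *hits* $v$ if $q_3(z^v(x))>0$. This property is invariant under positive scaling of $x$. If $x$ does not hit $v$, then $S_v=T_v=0$ near $x$. A hit requires more than $0.7k$ correct signs, so Hoeffding's inequality gives
$$\Pr[x\text{ hits }v]\le e^{-0.08k}\qquad\text{for each fixed }x. \tag{8}$$

### 5.2 A descent direction exists unless the root is hit

**Lemma 7.** For any choice of keys, if $x$ does not hit the root, then there is $u$ with $|u|\le1$ such that $\langle\nabla f(y),u\rangle\le-5$ for almost every $y$ with $|y-x|<2$.

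*Proof.* We work with $\phi$. Let $\mathcal B$ be the open ball of radius $\sqrt k/20$ about a point $x$ that does not hit the root. After rescaling, it suffices to find $U$ with $|U|\le\sqrt k$ such that $\partial_U\phi\le-1/500$ almost everywhere on $\mathcal B$.

For $y,y'\in\mathcal B$ and any node $v$, at most $k/100$ entries of $z^v(y)$ and $z^v(y')$ differ by more than 1. Hence $q_{j+1}(z^v(y'))\ge q_j(z^v(y))-1$ for $j=1,2$. Call $v$ *finished* if $T_v\equiv1$ on $\mathcal B$. We obtain two implications.

(i) If $v$ is unfinished, then $q_1(z^v)<5$ on $\mathcal B$.

(ii) If $T_v>0$ somewhere on $\mathcal B$, then $S_v\equiv1$ on $\mathcal B$.

*Choosing a node.* Walk down from the root, which is unfinished. Stop at the current node $v$ if it is a leaf, if $S_v\equiv1$ on $\mathcal B$, or if its right child is finished. Otherwise $T_v\equiv0$ on $\mathcal B$, by (ii). In that case move to the right child if the left child is finished, and to the left child if it is not.

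The walk visits only unfinished nodes. It stops at a node $v$, of height $\ell$ say, for which $\Gamma_v=2^\ell G_v$ on $\mathcal B$. Let $U$ be supported on the register of $v$, with
$$U_i=\begin{cases}s^v_i&\text{if }z^v_i(x)<0,\\ s^v_i/25&\text{otherwise.}\end{cases}$$
Every entry of $z^v$ increases along $U$ at rate at least $2^{-\ell}/25$. In particular, $G_v$ and $T_v$ are nondecreasing along $U$.

*The contribution of the tree.* We claim that, almost everywhere on $\mathcal B$,
$$\partial_UE_{\rm root}\ge2^\ell\,\partial_UG_v. \tag{9}$$
Since $P_v$ involves only lower registers, $\partial_UE_v=2^\ell\partial_UG_v$. Now let $p$ be a proper ancestor of $v$, with children $a,b$ at height $\ell'$. The term $\Gamma_p$ involves only the registers of $p$ and $b$. It is nondecreasing along $U$ if $v=b$, and constant along $U$ otherwise.

* Suppose the walk moved from $p$ to $b$. Then $T_a\equiv S_a\equiv1$, so
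$$E_p=\Gamma_p+2^{\ell'}G_a+D_{\ell'}+E_b.$$
The term $G_a$ does not involve the register of $v$. Thus $\partial_UE_p\ge\partial_UE_b$.

* Suppose the walk moved from $p$ to $a$. Write
$$E_p=\Gamma_p+E_a+T_a\,(D_{\ell'}+E_b-P_a).$$
If $a\ne v$, then $T_a\equiv0$. If $a=v$, the bracket is nonnegative and does not involve the register of $v$, while $T_a$ is nondecreasing along $U$. In both cases $\partial_UE_p\ge\partial_UE_a$.

Induction along the walk proves (9).

*The contribution of $\Pi$.* Let $\pi(y)$ be the fraction of entries of $z^v(y)$ that are below $-1$. Consider a coordinate with $|z_i^v(y)-z_i^v(x)|\le1$. The derivative of $(|y_i|-2^\ell)_+$ along $U$ equals $-1$ if $z_i^v(y)<-1$, and is at most $1/25$ otherwise. There are at most $k/100$ other coordinates, and each exceeds these bounds by at most 1. Therefore
$$\partial_U\Pi(y)\le\frac1{25}\Big(\frac1{20}-\pi(y)\Big).$$

If $q_1(z^v(y))\le-5$, then $\pi(y)\ge1/10$, and (9) gives $\partial_U\phi\le-1/500$.

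Otherwise $|q_1(z^v(y))|<5$, by (i). Then $2^\ell\partial_UG_v\ge1/250$, and $\partial_U\phi\le1/500-1/250=-1/500$. $\square$

### 5.3 Hitting the root takes many queries

The function $f$ is continuous, and polynomial on each cell of a finite hyperplane arrangement. Include all hyperplanes $x_i=\pm x_j$, $i\ne j$, in this arrangement.

Let $\nu(\eta)=(\eta,\eta^2,\dots,\eta^n)$. A nonconstant affine function evaluated at $x+\nu(\eta)$ is a nonzero polynomial in $\eta$ of degree at most $n$. So for fixed $x$ and small $\eta>0$, the point $x+\nu(\eta)$ stays in one open cell, at distance at least a constant times $\eta^n$ from its boundary. Define
$$g(x)=\lim_{\eta\downarrow0}\nabla f(x+\nu(\eta)).$$
Put
$$J=2^{h+1}-1,\qquad m=\Big\lfloor\frac{0.04k}{\log2k}\Big\rfloor,\qquad Q_0=J(m+1).$$

**Lemma 8.** A randomized algorithm making fewer than $Q_0$ calls to $x\mapsto(f(x),g(x))$ outputs a point hitting the root with probability at most $1/10$.

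*Proof.* Fix the random seed and count the output as a final query. Number the nodes $1,\dots,J$ in post-order: left subtree, right subtree, node. Let $f^{(j)}$ be obtained from $f$ by setting $S_v=T_v=0$ for all $v\ge j$. If $x$ hits no node $v\ge j$, then $f=f^{(j)}$ near $x$.

No key $s^v$ with $v>j$ occurs in $f^{(j)}$. Indeed, if $v$ is internal, its right child is $v-1\ge j$, so $\Gamma_v=0$. If $v$ is a leaf, then $v-1$ is a left child and $v$ lies in the subtree of its sibling. So $\Gamma_v$ is multiplied by $T_{v-1}=0$.

The key $s^j$ occurs in $f^{(j)}$ only through $q_1(z^j)$. On the open cell containing $x+\nu(\eta)$, this order statistic is attained at a single index $i$. Given $x$ and $s^1,\dots,s^{j-1}$, the oracle answer for $f^{(j)}$ is therefore determined by $(i,s^j_i)$. It takes at most $2k$ values.

Consider a simulated run with a pointer $j$, initially 1. On a query $x$, increase $j$ for as long as $x$ hits node $j$. If the pointer passes $J$, end the run. Otherwise answer using $f^{(j)}$.

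The simulated answer is correct unless $x$ hits a node beyond the pointer. The keys of those nodes are independent of the simulated run so far. By (8), such a hit occurs within $Q_0$ queries with probability at most $Q_0Je^{-0.08k}$.

When the pointer arrives at $j$, the history and the pending query are determined by $s^1,\dots,s^{j-1}$. Condition on those keys. The queries tested against node $j$ after at most $m$ answers from $f^{(j)}$ lie in a fixed set of size at most
$$\sum_{i\le m}(2k)^i\le2e^{0.04k}.$$
By (8), the pointer leaves $j$ after at most $m$ answers with probability at most $2e^{-0.04k}$.

Outside these events, the root cannot be hit until $J(m+1)$ queries have been answered. Since $k\ge1000h$,
$$Q_0Je^{-0.08k}+2Je^{-0.04k}\le1/10.\qquad\square$$

### 5.4 Smoothing, and hiding the gradient

We now make the instances smooth. For part (b), we also use one extra coordinate to make most gradients uninformative. This imitates, with an exact oracle, the stochastic oracle of Arjevani et al. [18] that reveals information only with small probability.

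Assume $5L_0\le\kappa$, and choose $p$ and $\chi$ as follows.

* In case (a), put $p=1$ and $\chi\equiv1$.
* In case (b), put $p=5L_0/\kappa$. Let $\chi:\mathbb R\to[0,2/p]$ be smooth and 1-periodic, with mean 1, and nonzero on at most a fraction $p$ of each period.

Let $\omega(s)=\int_0^s(\chi-1)$, so that $|\omega|\le1$.

Fix an algorithm as in Theorem 3, and suppose that $Q\le Q_0/(10p)$. We may assume that it is defined on every sequence of answers and always queries exactly $Q$ distinct points.

Let $\psi_1,\psi_2$ be independent random polynomials of degree $2Q$ in $\arctan y_1,\dots,\arctan y_d$, with independent centered Gaussian coefficients. Choose the variance so small that the event
$$\mathcal G=\{|\psi_i|\le1/10\text{ and }|\nabla\psi_i|\le1/10\text{ on }\mathbb R^d,\ \ i=1,2\}$$
has probability at least $9/10$. Polynomials of degree $2Q$ can interpolate arbitrary values and gradients at $Q$ distinct points. So the values and gradients of $\psi_i$ at any $Q$ distinct points form a nondegenerate Gaussian vector.

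Let $f_\eta$ be the convolution of $f(\cdot+\nu(\eta))$ with a smooth probability density supported in the ball of radius $\eta^{n+1}$. As $\eta\downarrow0$, we have $f_\eta\to f$ uniformly. By the first two paragraphs of §5.3, we also have $\nabla f_\eta(x)\to g(x)$ for every $x$.

For $y=(x,t)\in\mathbb R^n\times\mathbb R$, define
$$A(y)=f_\eta(x)+2t+\sqrt\eta\,\psi_1(y),$$
$$\Phi_\eta(y)=f_\eta(x)+\eta\,\omega(A(y)/\eta)+\psi_2(y).$$
The function $\Phi_\eta$ is $C^\infty$, and
$$\nabla\Phi_\eta=\chi(A/\eta)\big(\nabla f_\eta+2e_d+\sqrt\eta\,\nabla\psi_1\big)-2e_d-\sqrt\eta\,\nabla\psi_1+\nabla\psi_2. \tag{10}$$

**The algorithm must often hit the root.** Assume $\mathcal G$, and let $\eta$ be small. By (7) and (10),
$$\operatorname{Lip}\Phi_\eta\le5L_0/p\le\kappa,\qquad \Phi_\eta(0)-\inf\Phi_\eta\le10^5(h+1)2^h+1 .$$
We choose $h$ in §5.5 so that the second bound is at most $N$. Then $\Phi_\eta$ is a valid instance.

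Suppose $x$ does not hit the root, and take $u$ from Lemma 7. On the unit ball about $(x,t)$ we have $\langle\nabla f_\eta,u\rangle\le-5$. So the first term of (10) has nonpositive inner product with $(u,1)$, and
$$\langle\nabla\Phi_\eta,(u,1)\rangle\le-2+\sqrt2/5<-1.7 .$$
Since $|(u,1)|\le\sqrt2<1.7$, the point $(x,t)$ is not stationary.

Consequently, for all small $\eta$, the $x$-part of the output on $\Phi_\eta$ hits the root with probability at least
$$\tfrac9{10}\cdot\tfrac12=0.45. \tag{11}$$

**The limit $\eta\downarrow0$.** Here we do not condition on $\mathcal G$. Let $\mathsf O\varphi(y)$ denote $(\varphi(y),\nabla\varphi(y))$ in case (a), and $\nabla\varphi(y)$ in case (b).

Let $\chi_1,\dots,\chi_Q$ be the values of $\chi$ at independent uniform points of $[0,1]$. Define an *ideal oracle* that answers the $i$-th query $y=(x,t)$ with $I_i(y)+\mathsf O\psi_2(y)$, where
$$I_i(y)=\begin{cases}\big(f(x),\,(g(x),0)\big)&\text{in case (a)},\\ \big(\chi_i\,g(x),\ 2\chi_i-2\big)&\text{in case (b)}.\end{cases}$$

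**Lemma 9.** Fix the keys and the algorithm's seed. As $\eta\downarrow0$, the law of the answer sequence on $\Phi_\eta$ converges in total variation to its law under the ideal oracle.

*Proof.* Write $\varphi_\eta=\Phi_\eta-\psi_2$, which is independent of $\psi_2$.

First fix a tuple $Y=(y^1,\dots,y^Q)$ of distinct points. The vector $(A(y^i)/\eta)_i$ is a deterministic vector plus $\eta^{-1/2}$ times a fixed nondegenerate Gaussian vector. Modulo 1, all its nontrivial Fourier coefficients tend to zero. So it converges in law to the uniform distribution on the torus. By (10), $\mathsf O\varphi_\eta(Y)$ converges in law to $I(Y)=(I_i(y^i))_i$.

Let $\rho_Y$ be the density of the Gaussian vector $\mathsf O\psi_2(Y)$. It is bounded and continuous. An answer sequence $o$ determines the tuple $Y(o)$ of queries.

Condition on $\varphi_\eta$ and on the first $i$ answers. The next query is then fixed, and the coefficients of $\psi_2$ have the same conditional Gaussian law as if the first $i$ queries had been chosen in advance. Multiplying conditional densities and averaging over $\varphi_\eta$, we find that the answer sequence has density
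$$o\ \longmapsto\ \mathbb E\,\rho_{Y(o)}\big(o-\mathsf O\varphi_\eta(Y(o))\big).$$
For each $o$, this converges to $\mathbb E\,\rho_{Y(o)}(o-I(Y(o)))$. By the same argument, that limit is the density under the ideal oracle. Scheffé's lemma completes the proof. $\square$

The ideal run can be simulated by sampling $\psi_2$ and the $\chi_i$, and calling $(f,g)$ only when $\chi_i\ne0$. The expected number of calls is at most $pQ\le Q_0/10$. By Markov's inequality and Lemma 8, the ideal output hits the root with probability at most $1/5$.

By Lemma 9 and dominated convergence over the keys and the seed, this contradicts (11). Hence
$$Q>\frac{Q_0}{10p}. \tag{12}$$

### 5.5 Choice of parameters

Let $h$ be the largest integer with $10^5(h+1)2^h+1\le N$. Then $h\asymp\log N$ and $J\asymp N/\log N$.

Let $k$ be the largest multiple of 10 with $2(h+1)k\le d-1$ and $5L_0\le\kappa$. Then
$$k\asymp\min\{d/h,\ \kappa^2/h^4\}.$$
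The hypotheses of Theorem 3 give $k\ge1000h$ when $C$ is large enough. Moreover,
$$Q_0\gtrsim \frac{Nk}{\log N\,\log\kappa},\qquad k\gtrsim\frac{\min\{d,\kappa^2\}}{\log^4N}.$$
With $p=1$, inequality (12) gives part (a).

In case (b), we have $1/p\asymp\kappa/(h^2\sqrt k)$. So (12) gives
$$Q\gtrsim\frac{N\kappa\sqrt k}{\log^3N\,\log\kappa}\gtrsim\frac{N\kappa\min\{\sqrt d,\kappa\}}{\log^5N\,\log\kappa}.$$
This proves Theorem 3. $\square$

## References

[1] J. Zhang, H. Lin, S. Jegelka, S. Sra, A. Jadbabaie. Complexity of finding stationary points of nonsmooth nonconvex functions. ICML 2020. arXiv:2002.04130.

[2] D. Davis, D. Drusvyatskiy, Y. T. Lee, S. Padmanabhan, G. Ye. A gradient sampling method with complexity guarantees for Lipschitz functions in high and low dimensions. NeurIPS 2022. arXiv:2112.06969.

[3] L. Tian, K. Zhou, A. M.-C. So. On the finite-time complexity and practical computation of approximate stationarity concepts of Lipschitz functions. ICML 2022. arXiv:2112.09002.

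[4] A. Cutkosky, H. Mehta, F. Orabona. Optimal stochastic non-smooth non-convex optimization through online-to-non-convex conversion. ICML 2023.

[5] G. Kornowski, O. Shamir. An algorithm with optimal dimension-dependence for zero-order nonsmooth nonconvex stochastic optimization. JMLR 25, 2024.

[6] G. Kornowski. The complexity of finding stationary points in nonsmooth nonconvex optimization. arXiv:2609.17780, 2026.

[7] G. Kornowski, O. Shamir. On the complexity of finding small subgradients in nonsmooth optimization. Preprint, 2022.

[8] Y. Xia, X.-T. Yuan. On global joint lower bounds in zeroth-order nonconvex optimization. arXiv:2610.19652, 2026.

[9] G. Kornowski. The exponential price of determinism in nonsmooth nonconvex optimization. arXiv:2609.23837, 2026.

[10] Y. Ding, Y.-x. Yuan. Exponential deterministic query complexity of Goldstein stationarity. arXiv:2609.38082, 2026.

[11] L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. Random Structures & Algorithms 30, 2007.

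[12] H. J. Brascamp, E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. J. Functional Analysis 22, 1976.

[13] R. Kannan, L. Lovász, M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. Discrete & Computational Geometry 13, 1995.

[14] S. Sakaue. Tight regret bound for online inverse linear optimization via multiscale matrix weights. arXiv:2609.26978, 2026.

[15] A. Gupta, G. Guruganesh, H. Lin, V. Mirrokni, R. Paes Leme, D. P. Woodruff. Optimal and efficient online inverse optimization. arXiv:2610.08735, 2026.

[16] J. C. H. Lee, P. Valiant. Optimizing star-convex functions. FOCS 2016.

[17] C. H. Bennett. Time/space trade-offs for reversible computation. SIAM J. Computing 18, 1989.

[18] Y. Arjevani, Y. Carmon, J. C. Duchi, D. J. Foster, N. Srebro, B. Woodworth. Lower bounds for non-convex stochastic optimization. Mathematical Programming 199, 2023.
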